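\documentclass[3p]{elsarticle}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\wid}{wid}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\begin{document}

\begin{frontmatter}
\title{An upper volume bound for three-manifolds with injectivity radius
bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
For manifolds with injectivity radius bounded below, a bound on volume
implies precompactness in the Gromov--Hausdorff topology. In this paper we
prove the converse in dimension three, for Riemannian and for reversible
Finsler metrics, with no assumption on curvature. In fact the volume is
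bounded by a power of a covering number at a single scale, and the
exponent may be taken arbitrarily close to one. It follows that every
Gromov--Hausdorff limit of such manifolds has Hausdorff dimension three,
is rectifiable, and has normed tangent spaces almost everywhere. We also
show that a simply connected complete three-manifold without conjugate
points has cubic volume growth if it is doubling.
\end{abstract}
\end{frontmatter}

\section{Introduction}

The injectivity radius of a manifold controls its volume from below. By
the theorems of Berger \cite{Berger} and Croke \cite{Croke}, a ball in a
Riemannian $n$-manifold whose radius $r$ is at most half the injectivity
radius has volume at least $c_nr^n$, whatever the curvature may be. A
manifold of bounded volume and given injectivity radius can therefore be
covered by a bounded number of small balls. One would like to know whether
the implication can be reversed, or whether an arbitrarily large volume
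can be hidden at scales which the covering does not see.

For $n$-manifolds with a common lower bound on the injectivity radius the
problem takes (at least) three forms:
\begin{enumerate}
\item is the volume bounded in terms of the number of balls of one fixed
small radius needed to cover the manifold?
\item does precompactness in the Gromov--Hausdorff topology imply a bound
on the volume?
\item does every Gromov--Hausdorff limit have Hausdorff dimension $n$, and
is it Finslerian almost everywhere, in the sense that it is rectifiable
and almost all of its tangent cones are normed spaces?
\end{enumerate}
For surfaces the volume bound follows quickly from Crofton's formula. As
far as we know, all three questions have been open for every $n\geq3$. The
purpose of this paper is to answer them affirmatively for $n=3$. For
example, we show that if a closed three-manifold $M$ of injectivity radius
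greater than $2R$ is covered by $N$ balls of radius $R/(200k)$, where $k$
is any positive integer, then
\[
\vol M\leq N^{1+3/k}R^3.
\]
The term $3/k$ in the exponent is optimal up to a constant factor.

In earlier work the volume bound appears as a hypothesis. It is the source
of precompactness and of finite dimensionality in the applications to the
injectivity radius of the finiteness theorems of Yamaguchi \cite{Yam} and
of Grove, Petersen and Wu \cite{GPW}. Sormani and Wenger \cite{SW} proved
that limits of closed oriented manifolds which are uniformly linearly
locally contractible are rectifiable, provided that the volumes are
bounded. Basso, Marti and Wenger \cite{BMW} proved the corresponding
result for metric manifolds, provided that the Hausdorff measure is
finite. In dimension three, and under a bound on the injectivity radius,
our theorem supplies this missing hypothesis.

The third question is closely related to one which goes back to Busemann
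\cite{Bus}, namely how far a space with locally unique and extendable
geodesics (a G-space) must resemble a Finsler manifold. The known results,
for which see Fujioka and Gu \cite{FG}, assume either differentiability of
the distance or a synthetic curvature bound. We need neither, but we do
need the space to be a limit of smooth ones. We prove nothing about
G-spaces which are not such limits, and nothing in dimensions $n\geq4$.

It might be thought that Santal\'{o}'s formula would be enough, since it
bounds the volume of a region by the area of an enclosing surface.
However, we have no more control over areas than over volumes. The only
quantities that a covering controls directly are lengths, and so we
replace the enclosing surface by a finite collection of geodesic
triangles. Every geodesic leaving the region must link one of the
triangles, and in dimension three the measure of the geodesics which link
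a closed curve is bounded by the square of its length. In Euclidean space
this last fact is due to Pohl \cite{Pohl} and to Banchoff and Pohl
\cite{BP}. We derive it from the properties of the Hilbert form alone, so
that no curvature enters.

Section 2 fixes the notation, and in Section 3 we quote the results from
metric geometry that we need. In Section 4 we prove the inequality for
linking numbers, and in Section 5 we construct the triangles. The volume
bound follows in Section 6. Sections 7 and 8 contain the applications, to
limit spaces and to manifolds without conjugate points respectively. The
last section gives two examples which show the limits of the theorem.

\section{Finsler manifolds and the Hilbert form}

Throughout the paper $M$ is a connected smooth manifold of dimension
three, without boundary, and $F$ is a complete reversible Finsler function
on it, smooth and strongly convex off the zero section. The reader
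interested only in Riemannian metrics loses nothing by assuming $F$ to be
one. We refer to \cite{BCS} for the basic theory.

We denote the distance by $d$, and open and closed balls by $B(x,r)$ and
$\bar B(x,r)$. The unit tangent bundle is $\tau:SM\to M$. The geodesic
flow on it is $\varphi_t$, with generator $\xi$, and
$\gamma_v(t)=\tau(\varphi_tv)$.

The {\em injectivity radius} $\inj M$ is the supremum of the numbers
$\rho$ such that every geodesic of length $\rho$ is minimizing. Two points
$x,y$ with $d(x,y)<\inj M$ are joined by a unique minimizing geodesic
$[x,y]$, which depends continuously on them. For each $x$ the map
$(v,t)\mapsto\gamma_v(t)$ is a diffeomorphism of $S_xM\times(0,\inj M)$
onto a punctured ball. Open balls of radius less than $\inj M$ are
diffeomorphic to $\R^3$. (The exponential map is a $C^1$ diffeomorphism,
and can be smoothed.)

The {\em Hilbert form} on $SM$ and its exterior derivative are
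\[
\theta=p_i\,dx^i,\qquad \omega=d\theta=dp_i\wedge dx^i,
\qquad\mbox{where }p_i=\frac{\partial F}{\partial y^i}.
\]
The covector $p$ has dual norm $F^*(p)=1$. We have $\theta(\xi)=1$ and
$i_\xi\omega=0$, so that $\theta$ is invariant under the flow. So is the
{\em Liouville measure} $\nu=|\theta\wedge\omega^2|$. The
(Holmes--Thompson) {\em volume} of a Borel set $A\subset M$ is
\[
\vol A=\frac{1}{8\pi}\,\nu(\tau^{-1}A).
\]
For a Riemannian metric this is the usual volume. In general it differs
from the Hausdorff measure $\Ha^3$ of $d$ by a factor which is bounded
above and below by universal constants, by John's ellipsoid theorem.

The dimension enters through the following observation. If $\eta$ is any
2-form on $M$ then $\tau^*\eta\wedge\theta$ is a multiple of
$dx^1\wedge dx^2\wedge dx^3$, while each term of $\omega$ contains some
$dx^i$. Hence
\begin{equation}\label{vanish}
\tau^*\eta\wedge\theta\wedge\omega=0.
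\end{equation}

For a compactly supported 2-form $\eta$ we set
\[
\|\eta\|=\int_M\sup\{|\eta_x\wedge p|:F^*(p)\leq1\},
\]
the integrand being a density on $M$. On an oriented open set, $\eta$
defines the one-dimensional current $\alpha\mapsto\int\eta\wedge\alpha$,
and $\|\eta\|$ is its mass. The corresponding quantity for a curve is its
length.

\section{Some results on width and rectifiability}

The results of this section are not used in the proof of the upper bound,
only in its applications.

The (Urysohn) {\em width} $\wid Y$ of a compact metric space $Y$ is the
infimum of the numbers $w$ such that $Y$ has a finite open cover by sets
of diameter at most $w$, no four of which have a common point. This is the
usual 2-width; see \cite[Lemma 0.8]{Guth}. We need two elementary
properties of it.
\begin{enumerate}
\item[(W1)] If $f:Y\to Y'$ is a continuous surjection and
$d(y_1,y_2)\leq d(f(y_1),f(y_2))+\varepsilon$ for all $y_1,y_2$, then
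$\wid Y\leq\wid Y'+\varepsilon$.
\item[(W2)] If $Y_j\to Y$ in the Gromov--Hausdorff topology then
$\limsup\wid Y_j\leq\wid Y$.
\end{enumerate}
For the first, pull back a cover. For the second, embed all the spaces in
a common one, and shrink a given open cover of $Y$ to a closed cover.
Sufficiently small neighbourhoods of the closed sets again have no
fourfold intersections, and they cover $Y_j$ for large $j$.

The next theorem is contained in \cite{LLNR}, where it is proved with
Hausdorff content in place of Hausdorff measure. See also \cite{Pap}.

\begin{thm}[Liokumovich, Lishak, Nabutovsky and Rotman]\label{llnr}
There is a constant $C_0$ such that $\wid Y\leq C_0\,\Ha^3(Y)^{1/3}$ for
every compact metric space $Y$.
\end{thm}

A metric space is {\em rectifiable} if it is covered, up to an
$\Ha^3$-null set, by countably many Lipschitz images of subsets of $\R^3$.
It is {\em purely unrectifiable} if all of its rectifiable subsets are
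null. The following is \cite[Theorem 1.2]{Bate}.

\begin{thm}[Bate]\label{bate}
There is a constant $L$ with the following property. Let $S$ be a compact
purely unrectifiable metric space with $\Ha^3(S)<\infty$, and suppose that
$\liminf_{\rho\to0}\rho^{-3}\Ha^3(B(y,\rho))>0$ for almost every $y\in S$.
Then for every $\varepsilon>0$ there are an integer $m$ and an
$L$-Lipschitz map $f:S\to\ell_\infty^m$ which changes all distances by
less than $\varepsilon$ and satisfies $\Ha^3(f(S))<\varepsilon$.
\end{thm}

Finally we quote the basic facts about rectifiable spaces from \cite{Kir}.

\begin{thm}[Kirchheim]\label{kir}
A complete rectifiable metric space is covered, up to a null set, by
countably many sets $f(K)$, where $K\subset\R^3$ is compact and $f$ is
bi-Lipschitz. For each such $f$ and almost every $u\in K$ there is a norm
$\|\cdot\|_u$ on $\R^3$ such that
\[
d(f(u'),f(u''))=\|u'-u''\|_u+o(|u'-u|+|u''-u|),\qquad u',u''\in K.
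\]
\end{thm}

\section{Geodesics which link a closed curve}\label{linking}

In this section we fix a point $z\in M$, and numbers $r>0$ and $T$ with
$4r\leq T<\inj M$. We put $B=B(z,r)$ and
\[
\G(z)=\{v\in SM:\gamma_v(0)\notin B(z,3r),\ \gamma_v(T)\notin B(z,3r)\}.
\]
It is convenient to deal first with smooth forms, and to pass to curves
afterwards. So let $\beta$ be a smooth 1-form with compact support in $B$,
and define a function on $SM$ by $b(v)=\beta(v)$.

\begin{lem}\label{stokes}
We have
\[
\int_{-2r}^{2r}\int_{SM}b(v)\,b(\varphi_tv)\,d\nu(v)\,dt\leq2\|d\beta\|^2.
\]
\end{lem}

\begin{proof}
Let $W=SM\times(-2r,2r)$, with the two maps to $SM$ given by
$(v,t)\mapsto v$ and $(v,t)\mapsto\varphi_tv$. Denote the corresponding
pull-backs of $\tau^*\beta$ by $\beta_0$ and $\beta_1$, and those of
$\theta$ by $\theta_0$ and $\theta_1$. Then $\theta_1=\theta_0+dt$, so
that $d\theta_0=d\theta_1=\omega$. From (\ref{vanish}),
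\[
d\beta_0\wedge\theta_0\wedge\omega=0,\qquad
d\beta_1\wedge\theta_1\wedge\omega=0.
\]
If $\gamma_v(0)$ and $\gamma_v(t)$ both lie in the support of $\beta$ then
$|t|$, which is their distance apart, is bounded away from $2r$. All the
6-forms and 5-forms which follow therefore have compact support in $W$.

Orient $W$ by $\theta_0\wedge dt\wedge\omega^2$. The kernel of $\omega^2$
is spanned by $\xi$ and $\partial/\partial t$, and
$(\beta_0\wedge\beta_1)(\xi,\partial/\partial t)=b(v)b(\varphi_tv)$. The
integral in the statement is thus
$\int_W\beta_0\wedge\beta_1\wedge\omega^2$. Now the two identities above
give
\begin{align*}
d(\beta_0\wedge\beta_1\wedge\theta_0\wedge\omega)
&=\beta_0\wedge\beta_1\wedge\omega^2
-\beta_0\wedge d\beta_1\wedge\theta_0\wedge\omega,\\
d(\beta_0\wedge d\beta_1\wedge\theta_0\wedge\theta_1)
&=d\beta_0\wedge d\beta_1\wedge\theta_0\wedge\theta_1
+\beta_0\wedge d\beta_1\wedge\theta_0\wedge\omega.
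\end{align*}
Adding these and applying Stokes's theorem we obtain
\begin{equation}\label{pohl}
\int_W\beta_0\wedge\beta_1\wedge\omega^2
=-\int_W(d\beta_0\wedge\theta_0)\wedge(d\beta_1\wedge\theta_1).
\end{equation}
On each of the halves $t>0$ and $t<0$ of $W$, the map
$(v,t)\mapsto(x,y)=(\gamma_v(0),\gamma_v(t))$ is a diffeomorphism onto an
open subset of $M\times M$. At each point the integrand on the right of
(\ref{pohl}) is the pull-back of $(d\beta_x\wedge p)\wedge(d\beta_y\wedge
p')$, where $p$ and $p'$ are covectors of dual norm 1. Each half therefore
contributes at most $\|d\beta\|^2$ in absolute value.
\end{proof}

The left-hand side of (\ref{pohl}) is the integral of a square over the
space of geodesics meeting $B$. The next lemma expresses this in a way
which avoids having to construct that space.

\begin{lem}\label{square}
Let $J(v)=\int_0^Tb(\varphi_tv)\,dt$. Then
$\int_{\G(z)}J^2\,d\nu\leq2T\|d\beta\|^2$.
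\end{lem}

\begin{proof}
Put $U=\tau^{-1}B$. For $v\in U$ let
$D(v)=\{t\in[-2r,2r]:\varphi_tv\in U\}$, let $m(v)>0$ be the length of
$D(v)$, and let $I(v)=\int_{D(v)}b(\varphi_tv)\,dt$. Geodesics of length
$4r$ are minimizing, and any two points of $B$ are less than $2r$ apart.
It follows that $D(\varphi_tv)=D(v)-t$ for $t\in D(v)$. Thus $m$ and $I$
take the same values at $\varphi_tv$ as at $v$.

Set $g=I/m$ on $U$, and $g=I=0$ elsewhere; $g$ is bounded. By the
invariance of $\nu$,
\begin{align*}
\int_{SM}gI\,d\nu
&=\int_{-2r}^{2r}\int_{SM}g(v)\,b(\varphi_tv)\,d\nu(v)\,dt\\
&=\int_{U}b(w)\left(\int_{-2r}^{2r}g(\varphi_{-t}w)\,dt\right)d\nu(w)
=\int_{U}bI\,d\nu.
\end{align*}
By Lemma~\ref{stokes} this is at most $2\|d\beta\|^2$.

Now let $v\in\G(z)$, and suppose that $\varphi_tv\in U$ for some
$t\in[0,T]$. Then $2r<t<T-2r$. Moreover, since $\gamma_v$ is minimizing on
$[0,T]$, all other such times are within $2r$ of $t$. So
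$I(\varphi_tv)=J(v)$, and $m(\varphi_tv)$ is the total time in $[0,T]$
which $\gamma_v$ spends in $B$. Hence
\[
J(v)^2=\int_0^T(gI)(\varphi_tv)\,dt,
\]
and this holds trivially if there is no such $t$. Since $gI\geq0$, the
integral of the right-hand side over $\G(z)$ is at most
$T\int_{SM}gI\,d\nu$.
\end{proof}

Next, orient $B$, and let $\Gamma$ be a piecewise smooth closed curve in
it. Suppose that $v\in\G(z)$ and that the arc $\gamma_v[0,T]$ does not
meet $\Gamma$. We define $\lk(v,\Gamma)$ to be the intersection number of
the arc with any 2-chain in $B$ whose boundary is $\Gamma$. The choice of
chain is immaterial, because $H_2(B)=0$ and the ends of the arc are
outside $B$. Evidently $\lk(v,\Gamma)$ is additive in $\Gamma$. The
vectors $v$ for which the arc does meet $\Gamma$ form a null set, since
they lie in the image of the four-dimensional set
$\tau^{-1}\Gamma\times[0,T]$ under $(w,t)\mapsto\varphi_{-t}w$.

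\begin{prop}\label{link}
If $\Gamma$ has length $\ell$ then
\[
\int_{\G(z)}\lk(v,\Gamma)^2\,d\nu(v)\leq2T\ell^2.
\]
\end{prop}

\begin{proof}
Identify $B$ with $\R^3$, and choose a smooth singular 2-chain $\Sigma$
with boundary $\Gamma$. Regard $\Sigma$ as a current, and convolve it with
a non-negative mollifier of integral 1 supported in the Euclidean ball of
radius $\varepsilon$. The result is represented by a smooth compactly
supported 1-form $\beta_\varepsilon$. Up to sign, $d\beta_\varepsilon$
represents an average of translates of $\Gamma$ through vectors of size at
most $\varepsilon$. The lengths of these translates tend to $\ell$, so
$\limsup\|d\beta_\varepsilon\|\leq\ell$.

The integral $J_\varepsilon(v)$ of $\beta_\varepsilon$ along
$\gamma_v[0,T]$ is, up to sign, the average of the intersection numbers of
the arc with the translates of $\Sigma$. If $v\in\G(z)$ and the arc misses
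$\Gamma$, then for small $\varepsilon$ all of these are equal to
$\lk(v,\Gamma)$. The result follows from Lemma~\ref{square} and Fatou's
lemma.
\end{proof}

In dimension $n$ the same calculation leaves a factor $\omega^{n-3}$ on
the right-hand side of (\ref{pohl}). This involves second derivatives of
the distance, over which we have no control, and it is for this reason
that the argument stops at $n=3$.

\section{Systems of triangles}

We now construct, from a finite set of points, a system of small triangles
which the geodesics cannot avoid linking. One could simply use all small
triangles with vertices in the set, at the cost of the exponent 3 in the
final result. To do better we use the sparse covers of Awerbuch and Peleg
\cite{AP}, whose short construction we include.

\begin{lem}\label{sparse}
Let $P$ be a pseudo-metric space with $N$ points, let $\rho>0$, and let
$k$ be a positive integer. There is a family of subsets $Q\subset P$,
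called clusters, each with a centre $c_Q\in P$, such that
\begin{enumerate}
\item every non-empty subset of $P$ of diameter at most $\rho$ is
contained in a cluster;
\item $Q\subset\bar B(c_Q,(2k+1)\rho)$;
\item $\sum_Q|Q|\leq N^{1+1/k}$.
\end{enumerate}
\end{lem}

\begin{proof}
To begin with call every point active. Choose an active point $c$, and for
$0\leq j\leq k$ let $W_j$ be the union of the balls $\bar B(a,\rho)$ with
$a$ active and $d(a,c)\leq2j\rho$. Since $|W_0|\geq1$ and $|W_k|\leq N$,
there is some $j<k$ with $|W_{j+1}|\leq N^{1/k}|W_j|$. Make $W_{j+1}$ a
cluster with centre $c$, and call $W_j$ its kernel. Deactivate all points
$a$ with $d(a,c)\leq2(j+1)\rho$, and repeat until no active point remains.

Every ball $\bar B(a,\rho)$ lies in the cluster formed when $a$ is
deactivated, which gives the first property. The second is clear. The
kernel $W_j$ lies in $\bar B(c,(2j+1)\rho)$, whereas later kernels are
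unions of $\rho$-balls whose centres are further than $(2j+2)\rho$ from
$c$. The kernels are therefore disjoint, and the third property follows.
\end{proof}

In the next proposition $\G(z)$ and $\lk$ are as in
Section~\ref{linking}, for the stated values of $r$ and $T$. Triangles are
allowed to be degenerate.

\begin{prop}\label{triangles}
Suppose that $\inj M>2R$, let $k$ be a positive integer, and put
\[
T=2R,\qquad r=\frac{R}{10},\qquad\delta=\frac{R}{200k}.
\]
Let $P\subset M$ be a set of $N$ points. Then there is a list of at most
$N^{1+3/k}$ pairs $(z,\Gamma)$, where $\Gamma$ is a geodesic triangle in
$B(z,r)$ of length less than $2r$, with the following property. Let
$x\in M$ be such that each point at distance $R$ from $x$ is within
$\delta$ of $P$. Let $v\in S_xM$ be such that $\gamma_v[0,T]$ meets none
of the triangles. Then for some pair in the list, $v\in\G(z)$ and
$\lk(v,\Gamma)$ is odd.
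\end{prop}

\begin{proof}
Put $\rho=3\delta$ and $s=(2k+1)\rho$, so that $s\leq9k\delta=0.45\,r$.

Apply Lemma~\ref{sparse} to $P$. Let $E$ be the set of pairs $e=(Q,a)$,
where $Q$ is a cluster and $a\in Q$. We think of $e$ as the edge
$[a,c_Q]$, which has length at most $s$, and call $a$ its foot. We have
$|E|\leq N^{1+1/k}$. Define the distance between two edges to be the
distance between their feet, and apply Lemma~\ref{sparse} again, this time
to $E$. We obtain clusters $\C\subset E$ with
\[
\sum_\C|\C|\leq N^{(1+1/k)^2}\leq N^{1+3/k}.
\]
Let $z_\C$ be the foot of the centre of $\C$. For each $\C$, and each
$e=(Q,a)\in\C$, we put on the list the point $z_\C$ together with the
triangle
\[
\Gamma_{\C,e}=[z_\C,a]+[a,c_Q]+[c_Q,z_\C].
\]
This lies in $\bar B(z_\C,2s)\subset B(z_\C,r)$, and its length is at most
$4s<2r$. Note that any closed path made up of edges of $\C$ is, as a
chain, an integer combination of the triangles $\Gamma_{\C,e}$, since the
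sides through $z_\C$ cancel.

Now let $x$ and $v$ be as in the statement, and let $S$ be the set of
points at distance $R$ from $x$, which is a smooth 2-sphere. Triangulate
$S$ by simplices of diameter at most $\delta$. We define a continuous map
$h:S\to M$ as follows. Send each vertex to a point of $P$ within $\delta$
of it. The images $a,a'$ of the ends of a 1-simplex then satisfy
$d(a,a')\leq\rho$, so they lie in a common cluster $Q$. Choose one such
cluster, and map the 1-simplex to the path $[a,c_Q]+[c_Q,a']$. The
boundary of a 2-simplex $\sigma$ is thereby mapped to a closed path
$\Gamma_\sigma$ consisting of six edges. Their feet are the images of the
vertices of $\sigma$, and so form a set of diameter at most $\rho$. The
six edges therefore belong to a single cluster $\C(\sigma)$. Write
$z_\sigma$ for $z_{\C(\sigma)}$. The path $\Gamma_\sigma$ lies in the
contractible ball $B(z_\sigma,r)$, and we extend $h$ over $\sigma$ with
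values in that ball.

For $y\in\sigma$ we have $d(y,z_\sigma)\leq2\delta+s<r$, whence
$d(y,h(y))<2r$. Thus $h$ is homotopic to the inclusion of $S$, along
minimizing geodesics, within the $2r$-neighbourhood of $S$. The ends of
the arc $\gamma_v[0,T]$ are at distance at least $R=10r$ from $S$. So the
homotopy avoids them, and also $v\in\G(z_\sigma)$ for every $\sigma$. The
arc crosses $S$ exactly once, transversally, and so its intersection
number with $h$ is 1 modulo 2. The arc misses the image of the 1-skeleton,
which consists of sides of listed triangles. Hence
\[
\sum_\sigma\lk(v,\Gamma_\sigma)\equiv1\pmod2,
\]
where each term is computed in its own ball $B(z_\sigma,r)$. One of the
terms must be odd. By additivity, $\lk(v,\Gamma_{\C(\sigma),e})$ is then
odd for some $e\in\C(\sigma)$.
\end{proof}

\section{Volume and covering numbers}

We can now prove the main result.

\begin{thm}\label{main}
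Let $M$ be a complete Riemannian or reversible Finsler manifold of
dimension three, with $\inj M>2R>0$, and let $k$ be a positive integer.
Let $A\subset M$ be a Borel set whose closed $R$-neighbourhood is covered
by $N$ balls of radius $R/(200k)$. Then
\[
\vol A\leq N^{1+3/k}R^3.
\]
\end{thm}

\begin{proof}
Apply Proposition~\ref{triangles} to the set of centres of the balls. It
shows that $\tau^{-1}A$ is covered, up to a null set, by at most
$N^{1+3/k}$ sets of the form $\{v\in\G(z):\lk(v,\Gamma)\neq0\}$, where
$\Gamma$ has length less than $2r$. By Proposition~\ref{link} each of
these has Liouville measure at most $2T(2r)^2=0.16\,R^3$. It remains only
to divide by $8\pi$.
\end{proof}

For the applications we need the opposite inequality as well. It is well
known:\ for Riemannian metrics it is Croke's theorem, and in general it
follows from Gromov's work on the filling radius \cite{Gromov}. We give it
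in terms of width, because in that form it passes to limits.

\begin{lem}\label{lower}
If $\rho<\inj M$ then $\wid\bar B(x,\rho)\geq\rho/5$. Consequently there
is a universal constant $c>0$ such that $\vol B(x,\rho)\geq c\rho^3$.
\end{lem}

\begin{proof}
The ball $Y=\bar B(x,\rho)$ is a closed 3-cell. Suppose that it has a
finite cover by non-empty relatively open sets $U_i$ of diameter at most
$w<\rho/5$, with no fourfold intersections. The nerve $K$ of the cover has
dimension at most two. Let $g:Y\to K$ be the map defined by a subordinate
partition of unity.

Define $h:K\to M$ by sending the $i$th vertex to a point of $U_i$, and the
edges to minimizing geodesics. For a 2-simplex, choose a point $q$ common
to the three corresponding sets. The boundary of the simplex is mapped
into $B(q,3w)$, and we extend $h$ with values in this ball. For $y\in Y$
let $\sigma(y)$ be the simplex spanned by those $i$ for which $y\in U_i$.
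Then $g(y)\in\sigma(y)$ and $h(\sigma(y))\subset B(y,4w)$.

Let $K'$ be the union of the $\sigma(y)$ for $y\in\partial Y$. Since
$4w<\rho$, the set $h(K')$ does not contain $x$, and the homotopy from the
inclusion to $h\circ g$ along minimizing geodesics is a homotopy of maps
$(Y,\partial Y)\to(M,M\setminus\{x\})$. The inclusion is non-zero on
$H_3(\,\cdot\,;\Z_2)$. But $h\circ g$ factors through the pair $(K,K')$,
whose third homology vanishes. This contradiction proves the first
statement. The second follows from Theorem~\ref{llnr}, applied to
$\bar B(x,\rho/2)$.
\end{proof}

Let $M$ be closed, and let $N(\delta)$ be the least number of balls of
radius $\delta$ which cover it. A maximal $\delta$-separated set has at
least $N(\delta)$ points, and the balls of radius $\delta/2$ about them
are disjoint. So for $2R<\inj M$ and $\delta=R/(200k)$ we have the
two-sided estimate
\[
\tfrac18c\,N(\delta)\,\delta^3\leq\vol M\leq N(\delta)^{1+3/k}R^3,
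\]
in which the first inequality holds for every $\delta<\inj M$.

\begin{cor}\label{precompact}
A family of closed Riemannian or reversible Finsler three-manifolds whose
injectivity radii have a positive lower bound is precompact in the
Gromov--Hausdorff topology if and only if the volumes are bounded.
\end{cor}

\begin{proof}
By Gromov's criterion, a family of compact length spaces is precompact if
and only if $N(\delta)$ is bounded on it for each $\delta>0$. Now use the
two inequalities above.
\end{proof}

\section{Limit spaces}

We turn to the third of the questions in the Introduction. Once the volume
is bounded, rectifiability is to be expected from \cite{SW} and
\cite{BMW}. We give a proof because our manifolds need not be compact,
orientable or Riemannian. The idea of combining Theorem~\ref{bate} with a
topological lower bound is found in \cite{Bate} and \cite{BMW}.

\begin{thm}\label{limit}
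Let $M_j$ be complete Riemannian or reversible Finsler three-manifolds
with $\inj M_j>i>0$. Suppose that $(M_j,x_j)$ converges in the pointed
Gromov--Hausdorff topology to a proper metric space $(X,x)$. Then
\begin{enumerate}
\item each bounded subset of $X$ is covered by $O(\varepsilon^{-3})$ balls
of radius $\varepsilon$ as $\varepsilon\to0$, and so has finite measure
$\Ha^3$;
\item $\Ha^3(B(y,\rho))\geq c'\rho^3$ for all $y\in X$ and $\rho\leq i$,
with a universal constant $c'>0$;
\item $X$ is rectifiable;
\item for $\Ha^3$-almost every $y\in X$ the spaces $(X,d/\rho,y)$
converge, as $\rho\to0$, to a three-dimensional normed space.
\end{enumerate}
In particular every non-empty open subset of $X$ has Hausdorff dimension
three.
\end{thm}

\begin{proof}
1. Fix $a>0$ and put $R=i/2$. By convergence, for large $j$ the balls
$\bar B(x_j,a+2R)$ are covered by a bounded number of balls of radius
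$R/200$. By Theorem~\ref{main}, $\vol B(x_j,a+R)\leq V$ for some $V$
independent of large $j$. By Lemma~\ref{lower}, for $\varepsilon<R$ an
$\varepsilon$-separated subset of $B(x_j,a)$ has at most
$8V/(c\varepsilon^3)$ points. The same bound then holds for
$2\varepsilon$-separated subsets of $B(x,a)$.\\[5pt]
2. The ball $\bar B(y,\rho)$ is a Gromov--Hausdorff limit of closed balls
of radius $\rho$ in the $M_j$. By Lemma~\ref{lower} and (W2),
\begin{equation}\label{widthX}
\wid\bar B(y,\rho)\geq\rho/5\qquad(\rho\leq i).
\end{equation}
Now apply Theorem~\ref{llnr} to $\bar B(y,\rho/2)$.\\[5pt]
3. We begin with a remark about an arbitrary compact set $S\subset X$.
Since $\Ha^3$ is locally finite, almost every $y\in S$ satisfies
\begin{equation}\label{density}
\Ha^3(B(y,\rho)\setminus S)=o(\rho^3)\qquad(\rho\to0);
\end{equation}
see \cite[2.10.19]{Fed}. For such $y$, all points of $\bar B(y,\rho)$ are
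within $o(\rho)$ of $S$. Indeed, if one of them is at distance $t$ from
$S$ then the open ball of radius $t$ about it lies in
$B(y,2\rho)\setminus S$, and has measure at least $c't^3$.

Suppose that $X$ is not rectifiable. Then it contains a compact purely
unrectifiable set $S$ with $0<\Ha^3(S)<\infty$. By (\ref{density}) and
part 2, $S$ has positive lower density at almost all of its points. Fix
$y\in S$ satisfying (\ref{density}), and put $Y=\bar B(y,\rho)$. Take the
map $f$ of Theorem~\ref{bate} with $\varepsilon=\rho^4$, and extend it,
coordinate by coordinate, to an $L$-Lipschitz map on $X$. Since $Y$ lies
within $o(\rho)$ of $S$, $f$ changes distances in $Y$ by $o(\rho)$.
Moreover
\[
\Ha^3(f(Y))\leq\rho^4+L^3\Ha^3(Y\setminus S)=o(\rho^3).
\]
By (W1) and Theorem~\ref{llnr}, $\wid Y=o(\rho)$, which contradicts
(\ref{widthX}).\\[5pt]
4. Let $f(K)$ be one of the sets in Theorem~\ref{kir}. Almost every
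$u\in K$ is a Lebesgue density point of $K$ at which $\|\cdot\|_u$ exists,
and is such that (\ref{density}) holds for $y=f(u)$ and $S=f(K)$. The
first two properties imply that $(f(K),d/\rho,y)$ converges to
$(\R^3,\|\cdot\|_u,0)$. The third implies, by the remark in part 3, that
$(X,d/\rho,y)$ has the same limit.
\end{proof}

In particular, any G-space which is a limit of this kind is Finslerian
almost everywhere.

\section{Manifolds without conjugate points}

If $M$ is complete, simply connected and without conjugate points then
$\inj M=\infty$, and Theorem~\ref{main} applies at every scale. We say
that $M$ is {\em doubling at large scales} if there are $D$ and $\rho_0$
such that, for $\rho\geq\rho_0$, every ball of radius $2\rho$ is covered
by $D$ balls of radius $\rho$. For a general manifold this condition
allows polynomial volume growth of any degree.

\begin{cor}\label{cubic}
Let $M$ be a complete simply connected Riemannian or reversible Finsler
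three-manifold without conjugate points, which is doubling at large
scales. Then for all $x\in M$ and $R\geq256\rho_0$,
\[
cR^3\leq\vol B(x,R)\leq D^{40}R^3.
\]
\end{cor}

\begin{proof}
The lower bound is Lemma~\ref{lower}. The ball $B(x,4R)$ is covered by
$D^{10}$ balls of radius $R/256$. Apply Theorem~\ref{main} with $k=1$ and
$A=B(x,R)$.
\end{proof}

\begin{cor}\label{nil}
No complete simply connected Riemannian or reversible Finsler
three-manifold without conjugate points is quasi-isometric to the
three-dimensional Heisenberg group.
\end{cor}

\begin{proof}
The Heisenberg group is doubling and has volume growth of degree four. A
manifold quasi-isometric to it is doubling at large scales, and for large
$R$ its balls of radius $R$ contain at least a constant times $R^4$
disjoint balls of radius 1. By Lemma~\ref{lower} this contradicts
Corollary~\ref{cubic}.
\end{proof}

When the metric is Riemannian and is lifted from a closed nilmanifold,
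Corollary~\ref{nil} follows from known restrictions on the fundamental
group, due to Croke and Schroeder \cite{CS} and extended by Ivanov and
Kapovitch \cite{IK}. Those arguments depend on the deck transformations.
Here the metric need have no isometries, and its curvature need not be
bounded.

\section{Examples}

We first show that the exponent in Theorem~\ref{main} cannot be replaced
by 1, and that it has the right form. There are closed hyperbolic
three-manifolds $M_j$ with injectivity radii $i_j\to\infty$ and volumes
$V_j\leq e^{bi_j}$, for some constant $b$. One may take congruence covers
of an arithmetic manifold; see \cite{KSV}. Fix $k$, and put $R=i_j/3$ and
$\delta=R/(200k)$. A hyperbolic ball of large radius $\delta/2$ has volume
comparable with $e^\delta$, and so
\[
N(\delta)\leq CV_je^{-\delta}.
\]
Suppose that an inequality $V_j\leq C'N(\delta)^{1+\varepsilon}R^3$ holds
for all $j$, with $\varepsilon\geq0$ and with $C'$ possibly depending on
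$k$. Then
\[
e^{\delta}\leq C''V_j^{\varepsilon}R^3\leq C''e^{3b\varepsilon R}R^3.
\]
Letting $j\to\infty$ we find that $\varepsilon\geq1/(600bk)$. Thus the
term $3/k$ can be improved by at most a constant factor.

The second example shows that the hypothesis on the injectivity radius
cannot be omitted. Let $g_t$ be the metric on the unit three-sphere
obtained by stretching the Hopf fibres by the factor $t$. Its volume is
$2\pi^2t$. As $t\to\infty$ the distance functions increase uniformly to
the Carnot--Carath\'{e}odory distance of the standard contact structure.
So the metrics $g_t$, $t\geq1$, form a precompact family with unbounded
volume, and the limit space has Hausdorff dimension four. By
Theorem~\ref{limit} this behaviour is not special to the metrics $g_t$:\
along any sequence of closed Riemannian or reversible Finsler
three-manifolds converging to this space, the injectivity radius tends to
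zero.

\begin{thebibliography}{99}

\bibitem{AP} B.\ Awerbuch and D.\ Peleg, Sparse partitions, in:
Proc.\ 31st IEEE Symposium on Foundations of Computer Science (1990)
503--513.

\bibitem{BP} T.\,F.\ Banchoff and W.\,F.\ Pohl, A generalization of the
isoperimetric inequality, J.\ Differential Geom.\ 6 (1971) 175--192.

\bibitem{BCS} D.\ Bao, S.-S.\ Chern and Z.\ Shen, An Introduction to
Riemann--Finsler Geometry, Springer, 2000.

\bibitem{BMW} G.\ Basso, D.\ Marti and S.\ Wenger, Geometric and analytic
structures on metric spaces homeomorphic to a manifold, arXiv:2303.13490.

\bibitem{Bate} D.\ Bate, Purely unrectifiable metric spaces and
perturbations of Lipschitz functions, Acta Math.\ 224 (2020) 1--65.

\bibitem{Berger} M.\ Berger, Une borne inf\'{e}rieure pour le volume d'une
vari\'{e}t\'{e} riemannienne en fonction du rayon d'injectivit\'{e},
Ann.\ Inst.\ Fourier 30 (1980) 259--265.

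\bibitem{Bus} H.\ Busemann, The Geometry of Geodesics, Academic Press,
1955.

\bibitem{Croke} C.\,B.\ Croke, Some isoperimetric inequalities and
eigenvalue estimates, Ann.\ Sci.\ \'{E}cole Norm.\ Sup.\ 13 (1980)
419--435.

\bibitem{CS} C.\,B.\ Croke and V.\ Schroeder, The fundamental group of
compact manifolds without conjugate points, Comment.\ Math.\ Helv.\ 61
(1986) 161--175.

\bibitem{Fed} H.\ Federer, Geometric Measure Theory, Springer, 1969.

\bibitem{FG} T.\ Fujioka and S.\ Gu, Finsler structure of Busemann
G-spaces, arXiv:2606.13346.

\bibitem{Gromov} M.\ Gromov, Filling Riemannian manifolds, J.\
Differential Geom.\ 18 (1983) 1--147.

\bibitem{GPW} K.\ Grove, P.\ Petersen and J.-Y.\ Wu, Geometric finiteness
theorems via controlled topology, Invent.\ Math.\ 99 (1990) 205--213.

\bibitem{Guth} L.\ Guth, Volumes of balls in Riemannian manifolds and
Uryson width, J.\ Topol.\ Anal.\ 9 (2017) 195--219.

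\bibitem{IK} S.\ Ivanov and V.\ Kapovitch, Manifolds without conjugate
points and their fundamental groups, J.\ Differential Geom.\ 96 (2014)
223--240.

\bibitem{KSV} M.\,G.\ Katz, M.\ Schaps and U.\ Vishne, Logarithmic growth
of systole of arithmetic Riemann surfaces along congruence subgroups, J.\
Differential Geom.\ 76 (2007) 399--422.

\bibitem{Kir} B.\ Kirchheim, Rectifiable metric spaces: local structure
and regularity of the Hausdorff measure, Proc.\ Amer.\ Math.\ Soc.\ 121
(1994) 113--123.

\bibitem{LLNR} Y.\ Liokumovich, B.\ Lishak, A.\ Nabutovsky and R.\ Rotman,
Filling metric spaces, Duke Math.\ J.\ 171 (2022) 595--632.

\bibitem{Pap} P.\ Papasoglu, Uryson width and volume, Geom.\ Funct.\
Anal.\ 30 (2020) 574--587.

\bibitem{Pohl} W.\,F.\ Pohl, Some integral formulas for space curves and
their generalization, Amer.\ J.\ Math.\ 90 (1968) 1321--1345.

\bibitem{SW} C.\ Sormani and S.\ Wenger, Weak convergence of currents and
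cancellation, Calc.\ Var.\ Partial Differential Equations 38 (2010)
183--206.

\bibitem{Yam} T.\ Yamaguchi, Homotopy type finiteness theorems for certain
precompact families of Riemannian manifolds, Proc.\ Amer.\ Math.\ Soc.\
102 (1988) 660--666.

\end{thebibliography}

\end{document}
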